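\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\glu}{{:}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\ftwo}{\mathbb{F}_2}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tv}{\operatorname{TV}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Contrasts, squares and the cost of testing Fourier degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
This paper bounds the number of evaluations needed to test whether a
Boolean function has Fourier degree at most $d$, or is $\epsilon$-far
from every such Boolean function. The best known testers use about
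$4^d$ evaluations, while the known lower bounds are nearly linear in $d$.
We show that $4^{d-o(d)}$ evaluations are necessary at a distance
$\epsilon=2^{-o(d)}$, even for adaptive testers with two-sided error.
The base $4$ is therefore optimal among testers whose cost is polynomial
in $1/\epsilon$. For $\epsilon=1/8$ we prove a lower bound of order
$2^{2d/3}$, so the cost there is $2^{\Theta(d)}$. The proofs split
contrasts over hybrid points to obtain bilinear forms and squares, resembling
those for generalized Sobol' indices. They also show that learning a
Boolean function of degree $d$ takes $4^{d-o(d)}$ evaluations.
\end{abstract}

\section{Introduction}

The Fourier degree of a Boolean function is the order of the highest
interaction in its ANOVA decomposition. It is also the degree of the
real multilinear polynomial that represents the function.
\cite{nisan} showed that it is polynomially related to decision tree
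depth, and \cite{odonnell} describes its role in learning and
complexity theory.

This article is about the cost of checking that the degree is low.
A tester evaluates an unknown $f:\{0,1\}^n\to\{0,1\}$ at points of its
choice. It must accept if $f$ has degree at most $d$. It must reject if
$f$ differs from every Boolean function of degree at most $d$ on at
least a fraction $\epsilon$ of the points. The problem goes back to
\cite{diak}, whose upper bound was exponential in $d$ and whose lower
bound was polynomial in $d$. Both bounds have been improved since, but
the exponential gap between them has remained.

A small example shows where the difficulty lies. On $\{0,1\}^4$ let
$A=x_1x_2$ and $B=x_3x_4$, and put
\begin{align}\label{eq:example}
f=\max(A,B).
\end{align}
Then $f$ agrees with the quadratic $A+B$ at $15$ of the $16$ points.
That quadratic is not Boolean, because it equals $2$ where $A$ and $B$
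overlap. Two distinct quadratics differ in at least $4$ points, so we
must change at least $3$ values of $f$ to get a Boolean function of
degree $2$. A defect at one point has forced a larger repair.

The goal of this paper is to make that defect hard to find and the
repair very large. We construct a family of Boolean functions of degree
at most $d$ in $2d-o(d)$ variables with two properties. First, when two
members $A$ and $B$ overlap in one point, repairing~\eqref{eq:example}
means changing a fraction $2^{-o(d)}$ of all its values. Second, the
family is so large that detecting an overlap takes a constant fraction
of all possible evaluations. It follows that a tester needs
$4^{d-o(d)}$ evaluations, which matches the known upper bound.

The method has an analogue in \cite{owen}. There a variance component is
obtained from an alternating sum of evaluations at hybrid points.
Splitting the variables in that sum gives a bilinear form, and the form
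is a square when its two factors coincide. We use a similar splitting to count
functions instead of to estimate integrals. A function has low degree
when its two halves have low degree and share their highest order
contrasts. The number of low degree functions is then a sum of squares,
and the number with some prescribed values is a bilinear form. The
Cauchy--Schwarz inequality bounds the first from below and the second
from above. Those two bounds supply the two properties of the family.

Section~\ref{sec:back} gives notation and reviews earlier bounds.
Section~\ref{sec:squares} counts low degree functions and shows that a
random one is spread out on every set of points.
Section~\ref{sec:sparse} counts the possible repairs.
Section~\ref{sec:disj} shows that set disjointness stays hard on any
large family of inputs. Section~\ref{sec:main} combines these in the
main result, Theorem~\ref{thm:main}. That result needs $\epsilon$ to
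decrease with $d$, so Section~\ref{sec:fixed} gives a separate
exponential bound for fixed $\epsilon$. Section~\ref{sec:compare}
compares the bounds and applies the counting to learning.
Section~\ref{sec:conc} has conclusions.

\section{Background and notation}\label{sec:back}

For $x,z\in\{0,1\}^n$ and $u\subseteq\{1,\dots,n\}$, the hybrid point
$x_u\glu z_{-u}$ takes its coordinates in $u$ from $x$ and the others
from $z$. We write $\binom{k}{\le j}$ for $\sum_{0\le i\le j}\binom ki$,
and similarly $\binom{k}{\ge j}$ and $\binom{k}{>j}$. Empty sums are
zero. Entropy $H$ is measured in bits, and $\tv$ is total variation
distance. Throughout, $d\ge1$.

We use Hoeffding's inequality in the following form. A sum of $k$
independent variables, each confined to an interval of length one,
exceeds its mean by $t\ge0$ or more with probability at most
$\exp(-2t^2/k)$.

\subsection{Contrasts and degree}

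Every real function on $\{0,1\}^n$ has the expansion
\begin{align}\label{eq:contrast}
f(x)=\sum_u c_u(f)\prod_{j\in u}x_j,\quad\text{where}\quad
c_u(f)=\sum_{v\subseteq u}(-1)^{|u-v|}f(1_v\glu 0_{-v}).
\end{align}
The coefficient $c_u(f)$ is a contrast among hybrids of the all-one and
all-zero points. The degree of $f$ is the largest $|u|$ with
$c_u(f)\ne0$. A function is Boolean if its values are in $\{0,1\}$, and
$\cb_{n,d}$ is the set of Boolean functions on $\{0,1\}^n$ of degree at
most $d$. We need three standard facts \citep{odonnell}.

First, an integer valued function has integer contrasts. If $f$ is
Boolean and $|u|=d$, then $|c_u(f)|\le 2^{d-1}$, so $c_u(f)$ has at most
$2^{d+1}$ possible values.

Second, let $|f|$ be the number of points at which $f\ne0$. Then
\begin{align}\label{eq:minweight}
|f|\ge 2^{n-d}\quad\text{for nonzero $f$ of degree at most $d$.}
\end{align}
Indeed, if $u$ is a largest set with $c_u(f)\ne0$, then that coefficient
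survives every way of fixing the variables outside $u$.

Third, let $\chi_u(x)=(-1)^{\sum_{j\in u}x_j}$ and
$\wh F(u)=\e(F(x)\chi_u(x))$ for uniform $x$. Substituting
$x_j=(1-\chi_{\{j\}})/2$ in~\eqref{eq:contrast} shows that
\begin{align}\label{eq:gran}
\wh G(u)\in 2^{1-d}\mathbb{Z}\quad\text{for $G=1-2g$ and $g\in\cb_{n,d}$.}
\end{align}

Sections~\ref{sec:squares} to~\ref{sec:main} work just below $2d$
variables. For large $d$ we fix
\begin{align}\label{eq:param}
s=\bigl\lceil4\sqrt{d\ln d}\,\bigr\rceil,\qquad m=2d-s,
\qquad\text{and}\qquad N=2^m.
\end{align}
By Hoeffding's inequality,
\begin{align}\label{eq:tail}
\binom{j}{\ge (j+s)/2}\le 2^j\exp\Bigl(-\frac{s^2}{2j}\Bigr)
\le 2^jd^{-4},\quad\text{for $1\le j\le 2d$.}
\end{align}

\subsection{Testers}

The distance between two Boolean functions is the fraction of points
where they differ. A Boolean $f$ is $\epsilon$-far if its distance from
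every member of $\cb_{n,d}$ is at least $\epsilon$.

\begin{definition}
A tester is a randomized algorithm that evaluates a Boolean $f$ at
adaptively chosen points. It accepts each $f\in\cb_{n,d}$ with
probability at least $2/3$, and rejects each $\epsilon$-far $f$ with
probability at least $2/3$. The cost $Q(n,d,\epsilon)$ is the least
worst case number of evaluations made by any tester.
\end{definition}

The cost cannot decrease when $\epsilon$ decreases. Nor can it decrease
when $n$ increases. Adding unused variables to an $\epsilon$-far
function leaves it $\epsilon$-far, because in any approximation of
degree $d$ we could fix those variables at their best values.

\cite{diak} gave a tester of cost $\wt O(2^{6d}/\epsilon^2)$, where
$\wt O$ hides logarithmic factors. \cite{cgm} reduced the dependence on
$d$ to $\wt O(4^d)$, and \cite{bshouty} proved that
\begin{align}\label{eq:upper}
Q(n,d,\epsilon)=\wt O(4^d+2^d/\epsilon)\quad\text{for all $n$.}
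\end{align}
Lower bounds of order $d$ are due to \cite{cgm} and to \cite{bbm}. The
latter paper introduced reductions from communication complexity, and
Section~\ref{sec:main} is a reduction of that kind. \cite{hatami}
refined the bound to order $d/\sqrt\epsilon$. The work of \cite{saglam}
on parities gives order $d\log d$. We know of no earlier bound that is
superpolynomial in $d$ and $1/\epsilon$.

\section{Squares and bilinear forms}\label{sec:squares}

We will need to control two low degree functions at once, so we allow a
general alphabet.

\begin{definition}
Let $\Sigma$ be a nonempty finite set with maps
$\phi_1,\dots,\phi_r:\Sigma\to\{0,1\}$. A word of dimension $k$ is a map
$\omega:\{0,1\}^k\to\Sigma$. It is admissible if every
$\phi_i\circ\omega$ has degree at most $d$. The set of admissible words
is $\cw_k$. The signature of $\omega$ is the list of contrasts
$c_u(\phi_i\circ\omega)$ for $1\le i\le r$ and $|u|=d$.
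\end{definition}

Fixing one variable at $0$ or $1$ splits a word into two faces, each a
word of dimension one less. This splits every contrast of order $d+1$
that involves the variable into two contrasts of order $d$.

\begin{proposition}\label{prop:split}
For any variable $x_j$, a word is admissible if and only if its faces
$x_j=0$ and $x_j=1$ are admissible and have the same signature.
\end{proposition}
\begin{proof}
A function with faces $f_0$ and $f_1$ equals $f_0+x_j(f_1-f_0)$. It has
degree at most $d$ exactly when $f_0$ has degree at most $d$ and
$f_1-f_0$ has degree at most $d-1$. Apply this to each
$\phi_i\circ\omega$.
\end{proof}

The two faces of a random admissible word thus have their signature in
common, and given the signature they are independent and identically
distributed. This is the fixing design for Sobol' indices, with the
signature as the fixed input. Joining two faces is also a classical way
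to build correlation immune functions \citep{sieg}.

\subsection{The number of admissible words}

With no further conditions on the faces, the count is a sum of squares.

\begin{theorem}\label{thm:count}
For $k\ge d$,
$$\log_2|\cw_k|\ge 2^k\log_2|\Sigma|-r(d+1)\binom{k}{>d}.$$
\end{theorem}
\begin{proof}
Put $\kappa_k=2^k\log_2|\Sigma|-\log_2|\cw_k|$. All words of dimension
$d$ are admissible, so $\kappa_d=0$. Let $\lambda_\theta$ be the number
of words in $\cw_k$ with signature $\theta$. There are at most
$2^{r(d+1)\binom kd}$ signatures. By Proposition~\ref{prop:split} and
the Cauchy--Schwarz inequality,
$$|\cw_{k+1}|=\sum_\theta\lambda_\theta^2
\ge|\cw_k|^2\,2^{-r(d+1)\binom kd}.$$
That is, $\kappa_{k+1}\le2\kappa_k+r(d+1)\binom kd$. The result follows
by induction, because $\binom{k+1}{>d}=2\binom{k}{>d}+\binom kd$.
\end{proof}

\subsection{Prescribed values}

A large family of words can still be constant on a small set of points,
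and repairs might be concentrated on such a set. The next result rules
this out for $\cw_k$. Its proof is the chessboard estimate of
\cite{fils}, which appears in additive combinatorics as the
Gowers--Cauchy--Schwarz inequality \citep{gowers}.
Proposition~\ref{prop:split} provides the positivity that the estimate
requires.

\begin{theorem}\label{thm:spread}
Let $\omega$ be uniform on $\cw_k$, for $k\ge1$. For every
$E\subseteq\{0,1\}^k$ and $\sigma:E\to\Sigma$,
$$\Pr(\omega=\sigma\text{ on }E)\le|\cw_k|^{-|E|/2^k}.$$
\end{theorem}
\begin{proof}
Let $S$ assign a subset $S(x)\subseteq\Sigma$ to each point $x$. Write
$Z(S)$ for the number of admissible words with $\omega(x)\in S(x)$ for
all $x$.

Choose a variable $x_j$. Let $\lambda_\theta$ be the number of
admissible words of dimension $k-1$ and signature $\theta$ that obey $S$
on the face $x_j=0$. Define $\gamma_\theta$ in the same way for the face
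$x_j=1$. Let $S_0$ and $S_1$ be the assignments that copy the face
$x_j=0$, respectively $x_j=1$, of $S$ to both faces. By
Proposition~\ref{prop:split},
\begin{align}\label{eq:bilin}
Z(S)^2=\Bigl(\sum_\theta\lambda_\theta\gamma_\theta\Bigr)^2
\le\sum_\theta\lambda_\theta^2\sum_\theta\gamma_\theta^2=Z(S_0)Z(S_1).
\end{align}

For $z\in\{0,1\}^k$ and $0\le j\le k$, define
$S^{z,j}(x)=S(z_u\glu x_{-u})$ with $u=\{1,\dots,j\}$.
Apply~\eqref{eq:bilin} to $S^{z,j-1}$ and the variable $x_j$, and
multiply over $z$. This gives
$\prod_zZ(S^{z,j-1})\le\prod_zZ(S^{z,j})$. Since $S^{z,0}=S$,
$$Z(S)^{2^k}\le\prod_zZ(S^{z,k}).$$
The assignment $S^{z,k}$ equals $S(z)$ at every point. Now take
$S(x)=\{\sigma(x)\}$ on $E$ and $S(x)=\Sigma$ elsewhere. The factor for
$z$ is $1$ if $z\in E$ and is $|\cw_k|$ otherwise. Therefore
$Z(S)\le|\cw_k|^{1-|E|/2^k}$.
\end{proof}

We apply these theorems with $k=m$ from~\eqref{eq:param} and $r\le2$.
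Put $\delta=2(d+1)d^{-4}$, and let $\omega$ be uniform on all words of
dimension $m$. Then Theorem~\ref{thm:count} and~\eqref{eq:tail} give
\begin{align}\label{eq:large}
\Pr(\omega\in\cw_m)\ge2^{-\delta N}.
\end{align}
By Theorem~\ref{thm:spread}, each pattern on $E$ has conditional
probability at most $(2^\delta/|\Sigma|)^{|E|}$ given $\omega\in\cw_m$.
Hence any event $\mathcal{G}$ that depends only on the letters in $E$
satisfies
\begin{align}\label{eq:spread}
\Pr(\mathcal{G}\mid\omega\in\cw_m)\le2^{\delta|E|}\Pr(\mathcal{G}).
\end{align}

\section{Sparse polynomials}\label{sec:sparse}

The difference between $A+B$ and a nearby Boolean function of low degree
is a polynomial with few nonzero values. In this section we show that
such polynomials can be described with much less than one bit per
nonzero value.

\begin{definition}
A repair is a function $e:\{0,1\}^m\to\{-1,0,1,2\}$ of degree at most
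$d$ with $1\le|e|\le2^{m-2s-3}$.
\end{definition}

We begin modulo $2$. The following argument is due to \cite{klp}, with
the dimension count used by \cite{asw}. We include it to have explicit
constants when $d$ is near $m/2$.

\begin{proposition}\label{prop:rm}
Let $0\le k\le m$. Let $L$ be the number of functions
$p:\ftwo^m\to\ftwo$ that have degree at most $d$ over $\ftwo$ and
satisfy $|p|\le2^{m-k-2}$. Then
$$\log_2L\le8m\biggl(km+\binom{m-k}{\le d-k}\biggr).$$
\end{proposition}
\begin{proof}
For $y=(y_1,\dots,y_k)$ with $y_i\in\ftwo^m$, consider the derivative
$$D_yp(x)=\sum_{v\subseteq\{1,\dots,k\}}p\Bigl(x+\sum_{i\in v}y_i\Bigr).$$
It has degree at most $d-k$, and is zero if $k>d$. It is also zero if
the $y_i$ are linearly dependent. Otherwise it is constant on cosets of
their span, so it is determined by a polynomial of degree at most $d-k$
on a complementary subspace of dimension $m-k$. As $y$ and $p$ vary,
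there are thus at most $2^{km+\binom{m-k}{\le d-k}}$ derivatives.

Fix $x$ and choose $y$ uniformly. For $v\ne\emptyset$ the point
$x+\sum_{i\in v}y_i$ is uniform, so $D_yp(x)=p(x)$ with probability at
least $1-2^k2^{-k-2}=3/4$. Take $8m$ independent choices of $y$. By
Hoeffding's inequality, a strict majority of these derivatives agree
with $p$ at $x$, except with probability $\exp(-m)$. Because
$2^m\exp(-m)<1$, some choice works for all $x$. So $p$ is the pointwise
majority of $8m$ derivatives.
\end{proof}

\begin{proposition}\label{prop:repairs}
For all sufficiently large $d$ and every $W$, there are at most
$2^{W/d}$ repairs with $|e|=W$. There are none unless $W\ge2^{d-s}$.
\end{proposition}
\begin{proof}
The second claim is~\eqref{eq:minweight}. Suppose then that
$2^{d-s}\le W\le2^{m-2s-3}$. Put $j=\lceil\log_2W\rceil+3$ and $k=m-j$.
Then $2W\le2^{m-k-2}$ and $2^j\le16W$. Also $j\le m-2s$, which is the
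same as $d-s\ge(j+s)/2$. By~\eqref{eq:tail},
$$\binom{m-k}{\le d-k}=\binom{j}{\ge d-s}\le16Wd^{-4}.$$
For this $k$, the number $L$ in Proposition~\ref{prop:rm} therefore has
$\log_2L\le8m(m^2+16Wd^{-4})$.

A repair has integer contrasts, so its reduction modulo $2$ is one of
those $L$ functions. Fix a repair $e_0$ with $|e_0|=W$, and let $e$ be
another with $|e|=W$ and the same reduction. Then $(e-e_0)/2$ is integer
valued, has degree at most $d$, and has at most $2W$ nonzero values. Its
reduction modulo $2$ is again one of the $L$ functions. That reduction
determines $e$ modulo $4$, and hence determines $e$.

There are thus at most $L^2$ repairs with $|e|=W$, and
$2\log_2L\le128d^3+512Wd^{-3}$. This is at most $W/d$ for large $d$,
because $W\ge2^{d-s}$.
\end{proof}

\section{Disjointness on large families}\label{sec:disj}

In the set disjointness problem, one player holds $A\in\{0,1\}^N$,
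another holds $B\in\{0,1\}^N$, and they must decide whether
$A(x)=B(x)=1$ for some coordinate $x$. This takes order $N$ bits of
communication \citep{ks,razborov}. Our players will only hold low degree
functions, which are an exponentially small fraction of all inputs. We
need to know that this restriction does not help them.

For each coordinate $x$, take independent uniform bits $U_x$ and $V_x$,
and set
\begin{align}\label{eq:inputs}
A(x)=V_x(1-U_x)\quad\text{and}\quad B(x)=V_xU_x.
\end{align}
These $A$ and $B$ never overlap. The distribution and the information
theoretic approach are those of \cite{bjks}. We adapt their argument to
allow conditioning on the family.

\begin{theorem}\label{thm:disj}
Let $\ca\subseteq\{0,1\}^N$ satisfy $\Pr(A\in\ca,\,B\in\ca)\ge2^{-K}$
under~\eqref{eq:inputs}. Consider a protocol with public coins that
exchanges at most $\ell$ bits. Suppose that for inputs in
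$\ca\times\ca$ it accepts with probability at least $2/3$ if they do not
overlap, and with probability at most $1/3$ if they overlap in exactly
one coordinate. Then $\ell+K\ge N/700$.
\end{theorem}
\begin{proof}
Let $\Pi$ consist of the public coins, which we may take to be discrete,
and the messages. It determines the decision. Let $\mathcal{R}$ be the
event that $A,B\in\ca$. All entropies below are conditional on
$\mathcal{R}$. We have $H(U,V)\ge2N-K$ and $H(U)\le N$, and the coins are
independent of the inputs. So $H(V\mid U,\Pi)\ge N-K-\ell$, and by
subadditivity
\begin{align}\label{eq:entropy}
\sum_x\bigl(1-H(V_x\mid U,\Pi)\bigr)\le K+\ell.
\end{align}
Fix $x$ and define
$$\eta=\e\Bigl(\,\bigl|\Pr(V_x=1\mid U,\Pi,\mathcal{R})
-\Pr(V_x=0\mid U,\Pi,\mathcal{R})\bigr|\;\Big|\;\mathcal{R}\Bigr).$$
By the inequalities of Pinsker and Jensen, term $x$
of~\eqref{eq:entropy} is at least $\eta^2/(2\ln2)$. Since
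$2\cdot21^2\ln2<700$, it is enough to show that $\eta>1/21$.

For a value $t$ of $U_{-x}$ and bits $a$ and $b$, perform this
experiment. Draw $A$ and $B$ from~\eqref{eq:inputs} given $U_{-x}=t$,
without conditioning on $\mathcal{R}$, and then overwrite $(A(x),B(x))$
with $(a,b)$. Let $\mu_{ab}(\pi)$ be the probability that both inputs
are in $\ca$ and that the protocol then produces $\pi$. Put
$$Z_{ab}=\sum_\pi\mu_{ab}(\pi)\quad\text{and}\quad
\Gamma=\sum_\pi\bigl(|\mu_{10}(\pi)-\mu_{00}(\pi)|
+|\mu_{01}(\pi)-\mu_{00}(\pi)|\bigr),$$
all of which depend on $t$. The four values of $(U_x,V_x)$ give
$(a,b)=(0,0)$ twice, and $(1,0)$ and $(0,1)$ once each. Therefore
$$\eta=\sum_t\frac{\Pr(U_{-x}=t)}{4\Pr(\mathcal{R})}\,\Gamma
\quad\text{and}\quad
1=\sum_t\frac{\Pr(U_{-x}=t)}{4\Pr(\mathcal{R})}\,
(2Z_{00}+Z_{10}+Z_{01}).$$
Suppose that $\eta\le1/21$. Then for some $t$ the sum
$2Z_{00}+Z_{10}+Z_{01}$ is positive and at least $21\Gamma$. That sum is
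also at most $4Z_{00}+\Gamma$. For this $t$ we get $Z_{00}>0$ and
$\Gamma\le Z_{00}/5$.

The two inputs in the experiment are independent, because they depend on
disjoint sets of bits of $V$. For fixed coins, the input pairs that
produce $\pi$ form a product set. It follows that
$$\mu_{11}(\pi)\mu_{00}(\pi)=\mu_{10}(\pi)\mu_{01}(\pi)
\quad\text{and}\quad Z_{11}Z_{00}=Z_{10}Z_{01}.$$
Now $\alpha\beta\ge1-|\alpha-1|-|\beta-1|$ for $\alpha,\beta\ge0$, so
$$\mu_{11}(\pi)\ge\mu_{00}(\pi)-|\mu_{10}(\pi)-\mu_{00}(\pi)|
-|\mu_{01}(\pi)-\mu_{00}(\pi)|.$$
This holds trivially when $\mu_{00}(\pi)=0$. Sum it over the accepting
$\pi$. The inputs counted by $\mu_{00}$ do not overlap, and those
counted by $\mu_{11}$ overlap only at $x$. Hence
$$\frac13Z_{11}\ge\frac23Z_{00}-\Gamma\ge\frac7{15}Z_{00},$$
or $Z_{11}\ge1.4\,Z_{00}$. But $Z_{10}+Z_{01}\le2.2\,Z_{00}$ gives
$Z_{11}=Z_{10}Z_{01}/Z_{00}\le1.21\,Z_{00}$, a contradiction.
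\end{proof}

\section{The cost of testing}\label{sec:main}

We can now choose the family described in the introduction. It contains
the low degree functions that have little correlation with every repair.

\begin{theorem}\label{thm:main}
Let $d$ be sufficiently large and let $s=\lceil4\sqrt{d\ln d}\,\rceil$.
If $n\ge2d-s$ and $0<\epsilon\le2^{-2s-4}$, then
$$Q(n,d,\epsilon)\ge\frac{2^{2d-s}}{1500}.$$
\end{theorem}
\begin{proof}
By monotonicity we may take $n=m$ and $\epsilon=2^{-2s-4}$. Let $\ca$ be
the set of $A\in\cb_{m,d}$ for which
\begin{align}\label{eq:balanced}
\sum_x\Bigl(A(x)-\frac14\Bigr)\sgn e(x)<\frac{|e|}4
\quad\text{for every repair $e$,}
\end{align}
where $\sgn0=0$.

First we show that $\ca$ is large. Regard $\omega(x)=(U_x,V_x)$ as a
uniform word over $\Sigma=\{0,1\}^2$, and let $\phi_1$ and $\phi_2$ be
the two maps in~\eqref{eq:inputs}. Then $\omega\in\cw_m$ means that both
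$A$ and $B$ are in $\cb_{m,d}$. Without conditioning, the $A(x)$ are
independent with mean $1/4$. So a given repair $e$
violates~\eqref{eq:balanced} with probability at most $\exp(-|e|/8)$,
and the same is true for $B$. These events depend on only $|e|$ letters.
By~\eqref{eq:spread} and Proposition~\ref{prop:repairs},
$$\Pr(A\notin\ca\text{ or }B\notin\ca\mid\omega\in\cw_m)
\le2\sum_{W\ge2^{d-s}}2^{(1/d+\delta)W}\exp(-W/8)\le\frac12$$
for large $d$. With~\eqref{eq:large} this gives
$\Pr(A\in\ca,\,B\in\ca)\ge2^{-\delta N-1}$.

Next take any $A,B\in\ca$ and put $f=\max(A,B)$. If they do not overlap,
then $f=A+B\in\cb_{m,d}$. Suppose that they overlap in exactly one
point, and that some $g\in\cb_{m,d}$ is at distance less than $\epsilon$
from $f$. The function $e=A+B-g$ has degree at most $d$ and values in
$\{-1,0,1,2\}$. It is positive at the overlap, and
$|e|\le\epsilon N+1\le2^{m-2s-3}$. So $e$ is a repair. Where $e>0$ we
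have $A+B\ge1$, and where $e<0$ we have $A+B=0$. Consequently
$$\sum_x\Bigl(A(x)+B(x)-\frac12\Bigr)\sgn e(x)\ge\frac{|e|}2.$$
This contradicts the sum of~\eqref{eq:balanced} for $A$ and for $B$.
Therefore $f$ is $\epsilon$-far.

Finally, two players holding $A$ and $B$ can run a tester on $f$ with
public coins, by exchanging $A(x)$ and $B(x)$ whenever it asks for
$f(x)$. A tester of cost $q$ thus gives a protocol as in
Theorem~\ref{thm:disj}, with $\ell=2q$ and $K=\delta N+1$. Hence
$2q\ge N/700-\delta N-1$. Since $\delta\to0$, we have $q\ge N/1500$ for
large $d$.
\end{proof}

When $n=2d-s$, the tester must read a constant fraction of all values of
$f$. For larger $n$, Theorem~\ref{thm:main} and~\eqref{eq:upper} give
\begin{align}\label{eq:tight}
Q(n,d,\epsilon)=4^{d+o(d)}\quad\text{for all $n\ge2d$ and
$2^{-d}\le\epsilon\le2^{-2s-4}$.}
\end{align}
At the upper end of this range $1/\epsilon=2^{o(d)}$. It follows that if
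a family of testers has cost $C^d(n/\epsilon)^{O(1)}$ for a constant
$C$, then $C\ge4$.

The far functions in the proof differ from a real polynomial of degree
at most $d$ at a single point. \cite{bhr} obtained hard instances for
linear codes in a similar spirit, from words that violate a single check
and yet are far from the code. Here the single point also explains the
base $4$. If $p$ has degree at most $d$ and is not Boolean, then
$p(p-1)$ is nonzero and has degree at most $2d$.
By~\eqref{eq:minweight}, the defect occupies at least a fraction
$4^{-d}$ of the points, and our defects are nearly that small.

\section{Fixed distance}\label{sec:fixed}

The proof of Theorem~\ref{thm:main} does not extend to fixed $\epsilon$.
Applying Theorem~\ref{thm:count} inside a subcube of codimension about
$s/10$ produces far more sparse polynomials than the bound in
Proposition~\ref{prop:repairs} would allow at that size. In this section
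we use more variables and a different construction.

\subsection{Address functions}

Let $M=2^d$ and $w=\{1,\dots,d\}$. At each address $x\in\{0,1\}^d$ we
place a card with a label $L(x)\in\{1,\dots,M\}$ and a sign
$\xi(x)=\pm1$. For $y\in\{0,1\}^M$, define the Boolean function $f$ by
\begin{align}\label{eq:address}
F(x,y)=1-2f(x,y)=\xi(x)\chi_w(x)(-1)^{y_{L(x)}}.
\end{align}
Address functions were used for lower bounds on junta testing by
\cite{atici} and \cite{abrw}.

The degree of $f$ is at most $d+1$. It is at most $d$ exactly when the
variance components that contain all of $w$ vanish. Their total is the
superset importance $\Upsilon_w^2$, which \cite{liuowen} write as the
mean square of a contrast. In terms of the cross moments
$\Theta_{xx'}=\e_y(F(x,y)F(x',y))$, the analogue here of the Sobol'
matrix in \cite{owen}, it is
\begin{align}\label{eq:upsilon}
\Upsilon_w^2=4^{-d}\sum_{x,x'}\chi_w(x)\chi_w(x')\Theta_{xx'}
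=4^{-d}\sum_{j=1}^M\Bigl(\sum_{x:L(x)=j}\xi(x)\Bigr)^2.
\end{align}
The diagonal terms are the same for every arrangement of cards. Low
degree shows only in pairs of addresses that have equal labels and
opposite signs.

\begin{proposition}\label{prop:cards}
If the signs for each label sum to zero, then $f$ has degree at most
$d$. If $M/2$ of the labels each appear on exactly one card, then $f$ is
$1/8$-far.
\end{proposition}
\begin{proof}
The first claim follows from~\eqref{eq:upsilon}. For the second, suppose
that label $j$ appears once. For every $u\subseteq w$, the coefficient
of $\chi_u(x)(-1)^{y_j}$ in $F$ is $\pm2^{-d}$. By~\eqref{eq:gran} it
differs by at least $2^{-d}$ from the same coefficient of $G=1-2g$, for
any $g\in\cb_{d+M,d}$. There are $M^2/2$ such coefficients. By
Parseval's identity, the distance from $f$ to $g$ is
$\frac14\e((F-G)^2)\ge\frac14(M^2/2)4^{-d}=1/8$.
\end{proof}

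The use of~\eqref{eq:gran} to prove that a function is far follows the
approach of \cite{gopalan} to Fourier sparsity.

\subsection{Hiding the pairs}

If every label were on one or two cards, a tester could tell the two
cases apart after about $2^{d/2}$ addresses. We hide the informative
pairs among others that come from frequent labels. This device is from
the lower bounds for testing closeness of distributions in \cite{batu}
and \cite{valiant}. We give a direct proof because our signs must
balance exactly.

\begin{proposition}\label{prop:shift}
Let $Y$ be multinomial with $h$ trials and cell probabilities $\pi$. Let
$1_a$ and $1_b$ be the unit vectors for distinct cells with
$\pi_a,\pi_b\ge1/16$. Then $\tv(Y+1_a,Y+1_b)\le3/\sqrt h$.
\end{proposition}
\begin{proof}
Let $Y'$ have $h+1$ trials. Then
$\Pr(Y+1_a=z)=\Pr(Y'=z)z_a/((h+1)\pi_a)$, and similarly for $b$. So the
distance equals $\e|Y'_a/\pi_a-Y'_b/\pi_b|/(2h+2)$. The difference has
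mean zero and variance $(h+1)(1/\pi_a+1/\pi_b)\le32(h+1)$.
\end{proof}

\begin{theorem}\label{thm:fixed}
If $d\ge9$ and $n\ge d+2^d$, then $Q(n,d,1/8)>2^{2d/3}/32$.
\end{theorem}
\begin{proof}
We may take $n=d+M$. Let $h$ be the largest power of $2$ with
$h\le M^{2/3}/16$, so that $h\ge4$, and put $k=M/(4h)$. We form two
decks of $M$ cards. Both have $h$ heavy labels, each on $k$ positive and
$k$ negative cards. The other $M/2$ cards are light and come in $M/4$
pairs of opposite sign. In the first deck each pair has a label of its
own. In the second deck each light card has a label of its own. Rename
the labels by a uniform permutation, and deal the cards to the addresses
uniformly at random. By Proposition~\ref{prop:cards}, the first deck
always gives degree at most $d$, and the second always gives a $1/8$-far
function.

Consider a tester of cost at most $h$. We may show it the card at each
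address that it visits, and suppose that it visits exactly $h$
addresses. However it chooses them, it sees an ordered sample of $h$
cards without replacement. It suffices to show that the two
distributions of this sample are at distance less than $1/3$.

Keep each card independently with probability $p=1/(2k)=2h/M$. For
$(a,b)\ne(0,0)$, let $\Phi_{ab}$ be the number of labels with $a$
positive and $b$ negative cards kept. The number of cards kept has mean
$2h$ and variance at most $2h$ for either deck, so it is at least $h$
with probability at least $1-2/h\ge1/2$. In that event we can generate
the sample from $\Phi$, by naming the labels at random and taking the
first $h$ kept cards in a random order. The distance between the samples
is therefore at most twice the distance between the two laws of $\Phi$.

Keep the same cards in both decks. Let $J$ be the number of light pairs
with both cards kept, so that $\e(J)=Mp^2/4=h^2/M$. Apart from the unused
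cell $(0,0)$, the light part of $\Phi$ for the second deck is that for
the first plus $J\Delta$, where
$$\Delta=(1_{10}-1_{00})+(1_{01}-1_{11}).$$
The heavy part $Y$, with cell $(0,0)$ included, is independent of the
light cards. It is multinomial with $h$ trials and
$\pi_{ab}=\beta_a\beta_b$, where $\beta_a$ are the binomial
probabilities for $k$ and $p$. Here $\beta_0=(1-p)^k\ge1/2$ and
$\beta_1=kp(1-p)^{k-1}\ge1/4$, so the four cells in $\Delta$ have
probability at least $1/16$. Proposition~\ref{prop:shift} gives
$\tv(Y,Y+\Delta)\le6/\sqrt h$.

Conditioning on the light cards and using the triangle inequality, the
two laws of $\Phi$ are at distance at most
$6\,\e(J)/\sqrt h=6h^{3/2}/M$. The samples are then at distance at most
$12h^{3/2}/M\le12/64<1/3$. Hence $Q(n,d,1/8)>h>M^{2/3}/32$.
\end{proof}

\section{Comparisons}\label{sec:compare}

\subsection{Testing}

Table~\ref{tab:bounds} collects the bounds. For every fixed
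$\epsilon\le1/8$ and $n\ge d+2^d$, the cost is $2^{\Theta(d)}$. When
$\epsilon$ may be as small as $2^{-2s-4}$, the constant in the exponent
is given by~\eqref{eq:tight}.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Source & Type & Evaluations & Distance\\
\midrule
\cite{diak} & upper & $\wt O(2^{6d}/\epsilon^2)$ & any\\
\cite{bshouty} & upper & $\wt O(4^d+2^d/\epsilon)$ & any\\
\midrule
\cite{bbm} & lower & $\Omega(d)$ & fixed\\
\cite{saglam} & lower & $\Omega(d\log d)$ & fixed\\
Theorem~\ref{thm:fixed} & lower & $\Omega(2^{2d/3})$ & $1/8$\\
Theorem~\ref{thm:main} & lower & $4^{d-O(\sqrt{d\log d})}$
 & $2^{-\Theta(\sqrt{d\log d})}$\\
\bottomrule
\end{tabular}
\caption{\label{tab:bounds}
Bounds on $Q(n,d,\epsilon)$ for sufficiently large $n$. The lower bounds
allow adaptive testers with two-sided error.}
\end{table}

\subsection{Learning and counting}

It is natural to compare testing with learning $f$ outright.
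By~\eqref{eq:gran} and Parseval's identity, $1-2g$ has at most $4^{d-1}$
nonzero Fourier coefficients when $g\in\cb_{n,d}$. So
$\log_2|\cb_{n,d}|=O(d4^d\log n)$. Choosing any member of $\cb_{n,d}$
that fits $O(d4^d\log(n)/\epsilon)$ random evaluations then learns $f$
to within $\epsilon$. \cite{eis} prove lower bounds of order $2^d\log n$
for learning low degree functions. Theorem~\ref{thm:count} shows that
the base $4$ is correct here too, even at fixed accuracy.

\begin{proposition}\label{prop:learn}
Fix $0\le\epsilon<1/2$, and let $d$ be sufficiently large and
$n\ge2d-s$. Suppose that for every $f\in\cb_{n,d}$ an algorithm makes at
most $q$ evaluations and, with probability at least $2/3$, returns a
Boolean function within distance $\epsilon$ of $f$. Then
$q\ge(1/2-\epsilon)^22^{2d-s}$.
\end{proposition}
\begin{proof}
Taking $\Sigma=\{0,1\}$ and the identity map in~\eqref{eq:large} gives
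$|\cb_{m,d}|\ge2^{(1-\delta)N}$. Fix the coins so that the algorithm
succeeds on at least $2/3$ of these functions of the first $m$
variables. It then has at most $2^q$ outputs. The distance from one
output to a uniformly random Boolean function of those variables is an
average of $N$ independent terms in $[0,1]$, each of mean $1/2$. So each
output is within $\epsilon$ of at most $2^N\exp(-2(1/2-\epsilon)^2N)$ of
them. It follows that $q\ge2(1/2-\epsilon)^2N-\delta N-1$.
\end{proof}

Theorem~\ref{thm:count} can also be read as a count of orthogonal
arrays. A Boolean function of $n$ variables is $t$-resilient when its
sum modulo $2$ with the parity function has degree at most $n-t-1$.
For $0\le t\le n-2$, the theorem shows that there are at least
$$2^{2^n-(n-t)\binom{n}{\le t}}$$
such functions. This is $2^{(1-o(1))2^n}$ whenever
$t\le n/2-\sqrt{n\ln n}$. \cite{canfield} and \cite{kuperberg} give much
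more precise counts, but only for $t$ up to order $n/\log n$, or up to a
small multiple of $n$, respectively.

\section{Conclusions}\label{sec:conc}

Testing Fourier degree takes exponentially many evaluations. If the cost
is to be polynomial in $1/\epsilon$, then the base of the exponential is
$4$, as it is for learning. The proof rests on splitting one contrast
into two. The resulting square shows that low degree Boolean functions
are plentiful in almost $2d$ variables. The resulting bilinear form
shows that a typical one has no small region where it can be changed.

We have not found the base when $\epsilon$ is held fixed. For
$\epsilon\le1/8$ it lies between $2^{2/3}$ and $4$. Reaching $4$ by the
method of Section~\ref{sec:main} would require a family in which a single
overlap forces a constant fraction of the values to change.

\end{document}
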